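# Sharp Inequalities for Riesz Means below Berezin's Exponent on Arbitrary Open Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berezin's inequality bounds the Riesz means of order $\gamma\ge1$ of the Dirichlet eigenvalues of any open set by their Weyl expression. For $\gamma=0$ the same bound is Pólya's conjecture. We prove that the threshold $1$ can be lowered for all open sets of finite measure: in every dimension $d\ge2$ the inequality holds for $\gamma\ge\min(\gamma_*,C_0/\log d)$, with absolute constants $\gamma_*<1$ and $C_0$. Consequently, in all sufficiently high dimensions Pólya's conjecture holds for every cylinder, whatever its base and height.

The tools are matrix oscillation theory, estimates of kernels off the diagonal by phase volumes, and a commutator sum rule.

## 1 Introduction

**Riesz means.** Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a non-empty open set of finite measure, and let $\lambda_1\le\lambda_2\le\dots$ be its Dirichlet eigenvalues. For $\tau>0$ and $\gamma>0$ put

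$$N(\tau)=\#\{j:\lambda_j<\tau\},\qquad R_\gamma(\tau)=\sum_j(\tau-\lambda_j)_+^\gamma .$$

The corresponding Weyl expressions are

$$N^{\mathsf W}(\tau)=\frac{|\Omega|\,\tau^{d/2}}{(4\pi)^{d/2}\,\Gamma(1+d/2)},\qquad R^{\mathsf W}_\gamma(\tau)=\int(\tau-\mu)_+^\gamma\,dN^{\mathsf W}(\mu).$$

Pólya [21] conjectured that $N\le N^{\mathsf W}$. Berezin [4] proved that

$$R_\gamma(\tau)\le R_\gamma^{\mathsf W}(\tau)\qquad\text{for all }\tau>0\tag{1.1}$$

when $\gamma\ge1$; an equivalent inequality is due to Li and Yau [17]. If (1.1) holds for one exponent, it holds for all larger ones [1]. Pólya's conjecture is equivalent to (1.1) for all $\gamma>0$.

Exponents below $1$ have been reached only under geometric assumptions. Pólya's conjecture is known for tiling domains [22], balls [6], annuli [7] and certain products [12, 16]. Tang and Wang [25] recently proved it for bounded simply connected planar domains; see also [3]. Frank and Larson [8] proved (1.1) for convex domains and some $\gamma<1$ depending on $d$. For general open sets no exponent below $1$ seems to have been known in any dimension $d\ge 2$.

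**Arbitrary open sets.** We measure the boundary by

$$\varepsilon(t)=\frac1{|\Omega|}\int_\Omega\int_{\mathbb R^d\setminus\Omega}(4\pi t)^{-d/2}e^{-|x-y|^2/4t}\,dy\,dx\in(0,1).\tag{1.2}$$

**Theorem 1.1.** *There are absolute constants $\gamma_*\in(0,1)$, $C_0$ and $c_0>0$ with the following property. Let $d\ge2$ and*

$$\gamma\ge\gamma_d:=\min\Bigl(\gamma_*,\frac{C_0}{\log d}\Bigr).$$

*Then for every non-empty open set $\Omega\subset\mathbb R^d$ of finite measure and every $\tau>0$,*

$$R_\gamma(\tau)\le\bigl(1-c_0\,\varepsilon(d/\tau)\bigr)R^{\mathsf W}_\gamma(\tau).\tag{1.3}$$

**Cylinders.** Laptev [16] showed that $\omega\times\omega'$ satisfies Pólya's inequality if $\omega'$ satisfies it and has dimension at least $2$. An interval is not an admissible factor in this argument, because it calls for (1.1) on $\omega$ with $\gamma=\frac12$. In high dimensions Theorem 1.1 supplies this exponent.

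**Theorem 1.2.** *There is $d_0$ such that the following holds for $d\ge d_0$. Let $\omega\subset\mathbb R^{d-1}$ be any open set of finite measure and let $L>0$.*

(i) *The cylinder $\Omega=\omega\times(0,L)$ satisfies $N(\tau)\le N^{\mathsf W}(\tau)$ for all $\tau>0$.*

(ii) *The same is true for every open set $\Omega\subset\omega\times(-M,M)$, $M<\infty$, of measure $L|\omega|$ whose translates by $(0,jL)$, $j\in\mathbb Z$, are pairwise disjoint.*

**Remark 1.3.**

(i) By Weyl's law, the constant in (1.1) is sharp for every $\Omega$.

(ii) For a smooth bounded domain, $\varepsilon(t)\sim\sqrt{t/\pi}\,|\partial\Omega|/|\Omega|$ as $t\to0$. So for bounded $\gamma$ the correction in (1.3) has the order of the second Weyl term, in $\tau$ and in $d$.

(iii) We do not prove Pólya's conjecture for general sets. The exponent $\gamma_d$ tends to $0$, but it is positive.

**Ideas of proofs. I.** Two of our devices resemble ones in Ivrii's study [13] of the spectral function off the diagonal near a boundary. His theorems require smoothness, and we use none of them.

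The first device is to solve the problem exactly in one variable, and to bound the off-diagonal terms by the phase volume of the rays that carry them. In Section 3 we keep $x_d$ exact and separate the remaining frequencies into propagating and evanescent ones. The only off-diagonal term is the part of a kernel that joins a section of $\Omega$ to its complement, and its Hilbert–Schmidt norm is a phase volume. The result is

$$N(\tau)\le\bigl(1+C\varepsilon(d/\tau)\bigr)N^{\mathsf W}(\tau)\tag{1.4}$$

with $C$ independent of $d$. It is essential that (1.4) lacks the logarithm present in bounds of Courant's type [14, 20].

**Ideas of proofs. II.** The second device is to treat the two arguments of a kernel symmetrically, so that errors of first order cancel. In Section 4 we apply it to a sum rule of the kind introduced by Harrell and Stubbe [11] and used recently by Speciel [23]. We write this sum rule for a Gaussian Toeplitz operator that dominates the Dirichlet heat semigroup eigenvalue by eigenvalue.

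The spectral distribution of this operator then solves, up to a small error, the equation that characterizes the Gamma distribution. Stein's method [18, 24] shows that in high dimensions all sufficiently smooth decreasing spectral sums lie below their Weyl expressions, by a margin proportional to $\varepsilon$.

**Ideas of proofs. III.** In Section 5 we split $(\tau-\lambda)_+^\gamma$ into a main part and a small singular part. The main part produces a gain of order $\varepsilon$. By (1.4), the singular part loses only a small multiple of $\varepsilon$. The plan of combining an improved Berezin inequality with a remainder estimate comes from [8].

Throughout, $C$ and $c$ are positive absolute constants, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm. We write $D=-i\nabla$, and $\chi$ denotes both the indicator of $\Omega$ and multiplication by it.

## 2 The boundary functional

### 2.1 Change of scale

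Let $\hat\chi(\zeta)=\int_\Omega e^{-ix\cdot\zeta}dx$. By Plancherel's theorem,

$$d\sigma(\zeta)=(2\pi)^{-d}|\Omega|^{-1}|\hat\chi(\zeta)|^2d\zeta$$

is a probability measure, and

$$\varepsilon(t)=\int\bigl(1-e^{-t|\zeta|^2}\bigr)\,d\sigma(\zeta).\tag{2.1}$$

**Proposition 2.1.**

(i) *The function $\varepsilon$ increases, and $\varepsilon(j^2t)\le j\varepsilon(t)$ for $j\in\mathbb N$. Hence $\varepsilon(a^2t)\le2a\varepsilon(t)$ for real $a\ge1$.*

(ii) $\displaystyle\int\min\bigl(1,(t|\zeta|^2)^{5/8}\bigr)\,d\sigma\le C\varepsilon(t)$.

(iii) $\varepsilon(t)\le8\,\sigma\{t|\zeta|^2\ge1\}$.

*Proof.* (i) Monotonicity follows from (2.1). The function $v(y)=|\{x\in\Omega:x+y\notin\Omega\}|$ is subadditive. By (1.2), $|\Omega|\varepsilon(t)$ is the average of $v(\sqrt t\,y)$ against a fixed Gaussian measure. It remains to use $v(jy)\le jv(y)$.

(ii) By (2.1) and (i),

$$\sigma\{t|\zeta|^2\ge4^{-j}\}\le2\varepsilon(4^jt)\le2^{j+1}\varepsilon(t).$$

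Also $\min(1,r^{5/8})\le C\sum_{j\ge0}2^{-5j/4}\mathbf 1_{r\ge4^{-j}}$. The resulting series converges.

(iii) For $0\le r\le1$ we have $1-e^{-r/16}\le r/16\le(1-e^{-r})/8$. Therefore

$$\varepsilon(t)\le4\varepsilon(t/16)\le4\sigma\{t|\zeta|^2\ge1\}+\tfrac12\varepsilon(t).\qquad\square$$

### 2.2 The gain in Berezin's inequality

The next statement is needed only for finitely many dimensions, so its constant may depend on $d$. Other improvements of Berezin's inequality can be found in [9, 19].

**Proposition 2.2.** *There is $c_d>0$, depending only on $d$, such that*

$$R_1^{\mathsf W}(1)-R_1(1)\ge c_d\,\varepsilon(d)\,N^{\mathsf W}(1).\tag{2.2}$$

*Proof.* Let $\Pi$ be the projector in $L^2(\mathbb R^d)$ onto the Dirichlet eigenfunctions with $\lambda_j<1$, extended by zero. Then $\chi-\Pi$ is also a projector. We have

$$R_1^{\mathsf W}(1)=\|(1-|D|^2)_+^{1/2}\chi\|_2^2,\qquad R_1(1)=\|(1-|D|^2)_+^{1/2}\Pi\|_2^2-\|(|D|^2-1)_+^{1/2}\Pi\|_2^2 .$$

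So the left side of (2.2) equals

$$\Delta:=\|(1-|D|^2)_+^{1/2}(\chi-\Pi)\|_2^2+\|(|D|^2-1)_+^{1/2}\Pi\|_2^2 .$$

Let $P_1=\mathbf 1_{|D|\le1/2}$ and $P_2=\mathbf 1_{|D|\ge3/2}$. Then

$$\|P_2\chi P_1\|_2^2\le2\|(\chi-\Pi)P_1\|_2^2+2\|P_2\Pi\|_2^2\le3\Delta .$$

On the other hand,

$$\|P_2\chi P_1\|_2^2=(2\pi)^{-d}|\Omega|\int\bigl|\{\eta:|\eta|\le\tfrac12,\ |\eta+\zeta|\ge\tfrac32\}\bigr|\,d\sigma(\zeta)\ge2^{-d}N^{\mathsf W}(1)\,\sigma\{|\zeta|\ge2\}.$$

By Proposition 2.1(iii) and (i), $\sigma\{|\zeta|\ge2\}\ge\varepsilon(1/4)/8\ge\varepsilon(d)/(32\sqrt d)$. $\square$

## 3 Oscillation method

### 3.1 Counting in one variable

The following estimate is a form of the classical oscillation theory for matrix equations; compare [2, Chapter 10] and [10]. We include a proof.

**Proposition 3.1.** *Let $I=[s_0,s_1]$, and let $T_s:\mathcal H\to\mathcal K$, $s\in I$, be a measurable family of operators between separable Hilbert spaces with $\int_I\|T_s\|_2^2\,ds<\infty$. For $f\in L^2(I,\mathcal K)$ put*

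$$u_f(s)=\int_{s_0}^sT_r^*f(r)\,dr .$$

*Let $\mathcal L\subset L^2(I,\mathcal K)$ be a finite-dimensional subspace such that, for all $f\in\mathcal L\setminus\{0\}$,*

$$u_f(s_1)=0,\qquad\int_I\|f\|^2ds<\int_I\|T_su_f\|^2ds.\tag{3.1}$$

*Then*

$$\dim\mathcal L\le\frac1\pi\int_I\|T_s\|_2^2\,ds .$$

*Proof.* (a) Let $Q$ run through finite rank projectors increasing to the identity of $\mathcal H$. Replacing $T_s$ by $T_sQ$ replaces $u_f$ by $Qu_f$ and does not increase $\|T_s\|_2$. Since $\mathcal L$ is finite-dimensional, (3.1) persists for $Q$ large enough. So we may assume that $\mathcal H=\mathbb C^M$.

Next replace $\mathcal K$ by $\mathcal K\oplus\mathbb C^M$, $T_s$ by $(T_s,\eta\,\mathrm{Id})$ and $f$ by $(f,0)$. This preserves (3.1), and we may let $\eta\to0$ at the end. So we may also assume that $A(s):=T_s^*T_s\ge\eta^2>0$.

(b) Consider the compact operator $V:f\mapsto T_su_f$ on $\mathcal F=\{f:u_f(s_1)=0\}$. By (3.1), it has at least $\dim\mathcal L$ singular values greater than $1$.

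Let $f=\theta^2V^*Vf$ with $0<\theta<1$, and write $u=u_f$. Since $\mathcal F^\perp=\{T_sb:b\in\mathbb C^M\}$, there is $b\in\mathbb C^M$ such that

$$f=\theta T_sp,\qquad p(s)=\theta\int_s^{s_1}Au\,dr+b .$$

Thus

$$u'=\theta Ap,\qquad p'=-\theta Au,\qquad u(s_0)=u(s_1)=0 .$$

Let $U_\theta(s)$ be the unitary solution of $U'=i\theta AU$, $U(s_0)=\mathrm{Id}$. Then $p\pm iu=U_{\pm\theta}(s)p(s_0)$. Hence $p(s_0)$ is a fixed vector of

$$S_\theta=U_{-\theta}(s_1)^*U_\theta(s_1).$$

The map $f\mapsto p(s_0)$ is linear and injective. So the multiplicity of the singular value $\theta^{-1}$ is at most $\dim\ker(S_\theta-1)$.

(c) Duhamel's formula gives $\partial_\theta U_\theta(s_1)=iU_\theta(s_1)B_\theta$, where $B_\theta=\int_IU_\theta^*AU_\theta\,ds>0$. Therefore

$$-iS_\theta^*\partial_\theta S_\theta=B_\theta+S_\theta^*B_{-\theta}S_\theta>0 .$$

The trace of this matrix is $2\int_I\operatorname{Tr}A\,ds$.

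The family $S_\theta$ is real analytic and $S_0=\mathrm{Id}$. Its eigenvalues can therefore be written as $e^{i\phi_j(\theta)}$, where the $\phi_j$ are analytic, strictly increasing, and satisfy

$$\phi_j(0)=0,\qquad\sum_j\phi_j(1)=2\int_I\|T_s\|_2^2\,ds .$$

The $j$-th eigenvalue equals $1$ at most $\phi_j(1)/2\pi$ times for $\theta\in(0,1)$. Summation over $j$ completes the proof. $\square$

### 3.2 A phase volume

Let $m=d-1$. For $\eta\in\mathbb R^m$ put

$$k(\eta)=(1-|\eta|^2)_+^{1/2},\qquad\varkappa(\eta)=(|\eta|^2-1)_+^{1/2}.$$

For $z\in\mathbb R^m$ put

$$\Psi(z)=\int_{\mathbb R^m}\Bigl(k(\eta)\mathbf 1_{|\eta+z|\ge1}+\frac{(k(\eta+z)-k(\eta))^2}{\bigl|1-|\eta|^2\bigr|^{1/2}}\Bigr)d\eta .$$

**Proposition 3.2.** *For all $m\ge1$ and $z\in\mathbb R^m$,*

$$\Psi(z)\le C\min\bigl(1,(m|z|^2)^{5/8}\bigr)\int k\,d\eta .\tag{3.2}$$

*Proof.* (a) Put $\beta=m(1-|\eta|^2)$ and $\beta'=m(1-|\eta+z|^2)$. The integrand in $\Psi$ equals $m^{-1/2}J$, where

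$$J=\beta_+^{1/2}\mathbf 1_{\beta'\le0}+|\beta|^{-1/2}\bigl(\beta_+^{1/2}-\beta_+'^{\,1/2}\bigr)^2 .$$

Let

$$\Theta(\beta)=\mathbf 1_{\beta>-1}\bigl(|\beta|^{-3/4}+|\beta|^3\bigr).$$

Normalize $d\eta$ so that the unit ball has measure $1$. Then $\beta$ is distributed with density $\frac12(1-\beta/m)^{m/2-1}$ on $(-\infty,m)$. For $m\ge4$ and $\beta>-1$ this density is at most $Ce^{-\beta/4}$. For every $m$, the set $\{\beta\ge\frac12\}$ has measure $(1-\frac1{2m})^{m/2}\ge2^{-1/2}$. Hence, uniformly in $m\ge1$,

$$\int\Theta(\beta)\,d\eta=\int\Theta(\beta')\,d\eta\le C\int\beta_+^{1/2}\,d\eta .\tag{3.3}$$

(b) We claim that

$$J\le3\min\bigl(1,|\beta-\beta'|^{5/4}\bigr)\bigl(\Theta(\beta)+\Theta(\beta')\bigr).\tag{3.4}$$

First, $J\le2\beta_+^{1/2}+\beta'_+|\beta|^{-1/2}$. The last term is at most $\beta'_+$ if $\beta\le-1$. Otherwise it is at most $|\beta|^{-3/4}+\beta_+'^{\,3}$, by Young's inequality. This proves (3.4) with $1$ in place of the minimum.

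Next let $r=|\beta-\beta'|$. The first term of $J$ vanishes unless $0<\beta\le r$, and then it is at most $r^{5/4}\beta^{-3/4}$. For the second term we use

$$\bigl(\beta_+^{1/2}-\beta_+'^{\,1/2}\bigr)^2\le r^{5/4}\max(|\beta|,|\beta'|)^{-1/4}.$$

If $\beta,\beta'>0$, this holds because the left side is at most $\min\bigl(r,r^2/\max(\beta,\beta')\bigr)$. If exactly one of them is positive, it holds because the left side is at most $r$ and $r\ge\max(|\beta|,|\beta'|)$. If neither is positive, the left side vanishes.

So the second term of $J$ is at most $r^{5/4}|\beta|^{-3/4}$ when $\beta>-1$, and at most $r^{5/4}\beta'^{\,-1/4}\mathbf 1_{\beta'>0}$ when $\beta\le-1$. This proves (3.4).

(c) For $m|z|^2\ge1$, the bound (3.2) follows from (3.3) and (3.4). Let $m|z|^2\le1$. On the support of $\Theta(\beta)$ we have $|\eta|^2\le2$. The mean of $r^2=m^2(2\eta\cdot z+|z|^2)^2$ over a sphere $|\eta|=\mathrm{const}$ is then at most

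$$8m|z|^2+m^2|z|^4\le9m|z|^2 .$$

By Hölder's inequality, the mean of $r^{5/4}$ is at most $(9m|z|^2)^{5/8}$. The term containing $\Theta(\beta')$ is treated in the same way, with spheres $|\eta+z|=\mathrm{const}$. Now (3.3) gives (3.2). $\square$

### 3.3 The counting function

**Proposition 3.3.** *Estimate (1.4) holds with an absolute constant $C$.*

*Proof.* (a) By scaling we may take $\tau=1$. There is a subspace of $C_0^\infty(\Omega)$ of dimension $N(1)$ on which

$$q(w)=\int\bigl(|\nabla w|^2-|w|^2\bigr)dx$$

is negative definite. Write $x=(x',s)$, and regard $w$ as a function of $s$ with values in $L^2(\mathbb R^m)$. All functions in our subspace vanish for $s$ outside some bounded interval $I$. We use the notation

$$k=k(D'),\qquad\varkappa=\varkappa(D'),\qquad P=\mathbf 1_{|D'|<1},\qquad P^\perp=1-P,$$

and

$$\chi_s=\chi(\cdot,s),\qquad\mathcal C_s=[k,\chi_s].$$

Both $w$ and $w'=\partial_sw$ are supported in $\Omega$. Hence $\chi_sw'=w'$ and $(1-\chi_s)kw=\mathcal C_sw$. It follows that

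$$q(w)=\int\bigl(\|w'\|^2+\|\varkappa w\|^2-\|\chi_skw\|^2-\|\mathcal C_sw\|^2\bigr)ds\ge q_1(w)+q_2(w),$$

where

$$q_1(w)=\int\bigl(\|Pw'\|^2+\tfrac12\|P^\perp w'\|^2-\|\chi_skw\|^2-2\|\mathcal C_sPw\|^2\bigr)ds,$$

$$q_2(w)=\int\bigl(\tfrac12\|P^\perp w'\|^2+\|\varkappa w\|^2-2\|\mathcal C_sP^\perp w\|^2\bigr)ds .$$

Therefore $N(1)\le n_1+n_2$, where $n_i$ is the negative index of $q_i$ on our subspace.

(b) To estimate $n_1$, define $T_s:PL^2(\mathbb R^m)\to L^2(\mathbb R^m)^3$ by

$$T_s=\bigl(P\chi_sk^{1/2},\ \sqrt2\,P^\perp\chi_sk^{1/2},\ \sqrt2\,\mathcal C_sPk^{-1/2}\bigr).$$

The last entry is defined by its Fourier kernel. Part (d) shows that $\int\|T_s\|_2^2\,ds<\infty$.

To $w$ we assign $f=(Pw',\,2^{-1/2}P^\perp w',\,0)$. Then $T_s^*f=k^{1/2}\chi_sw'=k^{1/2}w'$. So $u_f=k^{1/2}w$, which vanishes at both ends of $I$. Moreover,

$$q_1(w)\ge\int\bigl(\|f\|^2-\|T_su_f\|^2\bigr)ds .$$

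Proposition 3.1 gives

$$n_1\le\frac1\pi\int\Bigl(\|\chi_sk^{1/2}\|_2^2+\|P^\perp\chi_sk^{1/2}\|_2^2+2\|\mathcal C_sPk^{-1/2}\|_2^2\Bigr)ds.\tag{3.5}$$

(c) By the Birman–Schwinger principle, $n_2$ is at most the number of singular values greater than $1$ of the operator

$$\sqrt2\,\mathcal C_sP^\perp\bigl(\tfrac12D_s^2+\varkappa^2\bigr)^{-1/2}$$

on $L^2(\mathbb R^d)$. This number is at most its squared Hilbert–Schmidt norm. Since

$$\frac1{2\pi}\int\frac{dp}{p^2/2+\varkappa^2}=\frac1{\sqrt2\,\varkappa},$$

we obtain

$$n_2\le\sqrt2\int\|\mathcal C_sP^\perp\varkappa^{-1/2}\|_2^2\,ds.\tag{3.6}$$

(d) The first term in (3.5) is exactly the Weyl expression:

$$\frac1\pi\int\|\chi_sk^{1/2}\|_2^2\,ds=\frac{|\Omega|}{\pi(2\pi)^m}\int k\,d\eta=N^{\mathsf W}(1).\tag{3.7}$$

Each of the other three operators in (3.5) and (3.6) has a Fourier kernel of the form $(2\pi)^{-m}\hat\chi_s(\xi-\eta)\Phi(\xi,\eta)$. By Plancherel's theorem in $s$, the integral in $s$ of its squared Hilbert–Schmidt norm is

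$$(2\pi)^{-m}|\Omega|\iint|\Phi(\eta+\zeta',\eta)|^2\,d\eta\,d\sigma(\zeta),\qquad\zeta=(\zeta',\zeta_d).$$

The three functions $|\Phi|^2$ add up to the integrand of $\Psi(\zeta')$. Hence

$$N(1)\le N^{\mathsf W}(1)+C(2\pi)^{-m}|\Omega|\int\Psi(\zeta')\,d\sigma(\zeta).$$

Now apply (3.2), (3.7) and Proposition 2.1(ii), using $m|\zeta'|^2\le d|\zeta|^2$. $\square$

## 4 Sum rule method

In this section $\Omega$ is bounded and $t>0$ is fixed. We write

$$n=d/2,\qquad Z=(4\pi t)^{-n}|\Omega|,\qquad\varepsilon=\varepsilon(t/4).$$

### 4.1 The comparison operator

On $L^2(\mathbb R^d)$ let

$$F=e^{-t|D|^2/2},\qquad K=F^{1/2}\chi F^{1/2}.$$

The operator $K$ is compact and $0\le K\le1$. It is injective, because $F^{1/2}\psi$ is real analytic and so cannot vanish on $\Omega$ unless $\psi=0$.

Let $\{\psi_a\}_{a\ge1}$ be an orthonormal basis of eigenfunctions of $K$, with eigenvalues $\mu_a=e^{-\ell_a/2}$ and $0\le\ell_1\le\ell_2\le\dots$. Since $\Omega$ is bounded, $x_jK$ and $D_jK$ are Hilbert–Schmidt. In particular, $x_j\psi_a$ and $D_j\psi_a$ lie in $L^2$. Put $e_a=t\|\nabla\psi_a\|^2$.

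**Proposition 4.1.**

(i) $\ell_a\le t\lambda_a$ *for all $a$.*

(ii) $\sum_a\mu_a^2=(1-\varepsilon)Z$, *and* $t\sum_j\|[D_j,K]\|_2^2\le4\varepsilon Z$.

(iii) $e_a\le\ell_a$ *for all $a$, and* $\sum_a\mu_a^2(\ell_a-e_a)\le2\varepsilon Z$.

*Proof.* (i) The $\mu_a$ are also the non-zero eigenvalues of $\chi F\chi$. Let $w$ be a unit vector in the span of the first $a$ Dirichlet eigenfunctions. Jensen's inequality gives

$$\langle w,Fw\rangle\ge e^{-t\|\nabla w\|^2/2}\ge e^{-t\lambda_a/2}.$$

The claim follows from the max–min principle.

(ii) We use the midpoint variables $\theta=(\xi+\eta)/2$ and $\zeta=\xi-\eta$. The squared modulus of the Fourier kernel of $K$ is

$$(2\pi)^{-2d}|\hat\chi(\zeta)|^2e^{-t|\theta|^2}e^{-t|\zeta|^2/4}.$$

Integration in $\theta$ gives

$$\|K\|_2^2=Z\int e^{-t|\zeta|^2/4}d\sigma,\qquad\sum_j\|[D_j,K]\|_2^2=Z\int|\zeta|^2e^{-t|\zeta|^2/4}d\sigma .$$

It remains to use (2.1) and the inequality $re^{-r}\le1-e^{-r}$.

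(iii) We have $F^{-1/2}\psi_a=\mu_a^{-1}\chi F^{1/2}\psi_a$, and hence $\|F^{-1/2}\psi_a\|^2=\mu_a^{-1}$. Jensen's inequality gives $e^{e_a/2}\le\mu_a^{-1}$, that is, $e_a\le\ell_a$. It also gives

$$\langle\psi_a,F\psi_a\rangle\ge e^{-e_a/2}\ge\mu_a\bigl(1+\tfrac12(\ell_a-e_a)\bigr).$$

Multiply by $\mu_a$ and sum over $a$. The left side becomes $\operatorname{Tr}KF=\operatorname{Tr}F\chi F=Z$. Now use (ii). $\square$

### 4.2 The sum rule

Let $\|h\|_{C^3}$ be the sum of the suprema over $[0,\infty)$ of $|h|,\dots,|h'''|$.

**Proposition 4.2.** *If $\|h\|_{C^3}<\infty$, then*

$$\Bigl|\sum_ae^{-\ell_a}\bigl(\ell_ah'(\ell_a)+(n-\ell_a)h(\ell_a)\bigr)\Bigr|\le C\varepsilon Z\|h\|_{C^3}.\tag{4.1}$$

*Proof.* (a) We have $[x_j,\chi]=0$ and $[x_j,F^{1/2}]=-\frac{it}2D_jF^{1/2}$. Therefore

$$[x_j,K]=-\tfrac{it}2(D_jK+KD_j).$$

For the matrix elements in the basis $\{\psi_a\}$ this means

$$(\mu_a-\mu_b)(x_j)_{ab}=\tfrac{it}2(\mu_a+\mu_b)(D_j)_{ab}.\tag{4.2}$$

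Put $\nu_{ab}=t\sum_j|(D_j)_{ab}|^2$. Then $\nu_{ab}=\nu_{ba}$ and $\sum_b\nu_{ab}=e_a$. By (4.2), $\nu_{ab}=0$ whenever $\ell_a=\ell_b$. Such pairs are omitted from all sums below.

The relation $[x_j,D_j]=i$ gives $2\operatorname{Im}\sum_b(x_j)_{ab}\overline{(D_j)_{ab}}=1$. Insert (4.2) and sum over $j$:

$$\sum_b\nu_{ab}\coth\frac{\ell_b-\ell_a}4=2n.\tag{4.3}$$

(b) Let $f(\ell)=e^{-\ell}h(\ell)$. Multiply (4.3) by $f(\ell_a)$ and sum over $a$. The double series converges absolutely. Indeed, by (4.2) and the Cauchy–Schwarz inequality, the sum of the moduli of its terms is at most

$$2\sup|h|\sum_j\|x_jK\|_2\|D_jK\|_2 .$$

We may therefore symmetrize in $a$ and $b$. Adding $\sum_ae_af'(\ell_a)=\sum_{a,b}\nu_{ab}f'(\ell_a)$, symmetrized in the same way, we obtain

$$\sum_a\bigl(nf(\ell_a)+e_af'(\ell_a)\bigr)=\sum_{a,b}\nu_{ab}\,\mathcal E(\ell_a,\ell_b),\tag{4.4}$$

where

$$\mathcal E(\ell,\ell')=\frac{f'(\ell)+f'(\ell')}2-\frac{f(\ell')-f(\ell)}4\coth\frac{\ell'-\ell}4 .$$

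(c) Let $r=\ell'-\ell>0$. On $[\ell,\infty)$, the function $f$ and its first three derivatives are bounded by $Ce^{-\ell}\|h\|_{C^3}$.

For $r\le1$ we have $\frac14\coth\frac r4=r^{-1}(1+O(r^2))$. The error estimate for the trapezoidal rule then gives $|\mathcal E|\le Cr^2e^{-\ell}\|h\|_{C^3}$. For $r\ge1$ we estimate each term separately and get $|\mathcal E|\le Ce^{-\ell}\|h\|_{C^3}$. In both cases

$$|\mathcal E(\ell_a,\ell_b)|\le C\|h\|_{C^3}(\mu_a-\mu_b)^2 .$$

Since $\sum_{a,b}\nu_{ab}(\mu_a-\mu_b)^2=t\sum_j\|[D_j,K]\|_2^2$, Proposition 4.1(ii) bounds the right side of (4.4) by $C\varepsilon Z\|h\|_{C^3}$.

By Proposition 4.1(iii), replacing $e_a$ by $\ell_a$ on the left side of (4.4) causes an error of the same size. Finally, $nf+\ell f'=e^{-\ell}(\ell h'+(n-\ell)h)$. $\square$

### 4.3 Smooth spectral sums

Let $\rho(\ell)=\ell^{n-1}e^{-\ell}/\Gamma(n)$. For a function $\varphi$ on $[0,\infty)$ put

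$$\bar\varphi=\int_0^\infty\varphi\rho\,d\ell,\qquad\|\varphi\|_*=\|\varphi\|_{L^1}+\|\varphi\|_{C^3}.$$

**Proposition 4.3.** *Let $n\ge4$ and $\|\varphi\|_*<\infty$. Then*

$$\Bigl|\sum_ae^{-\ell_a}\varphi(\ell_a)-(1-\varepsilon)Z\bar\varphi\Bigr|\le\frac Cn\,\varepsilon Z\|\varphi\|_* .\tag{4.5}$$

*Proof.* The function

$$h(\ell)=\frac1{\ell\rho(\ell)}\int_0^\ell(\varphi-\bar\varphi)\rho\,ds=-\frac1{\ell\rho(\ell)}\int_\ell^\infty(\varphi-\bar\varphi)\rho\,ds\tag{4.6}$$

solves

$$\ell h'+(n-\ell)h=\varphi-\bar\varphi .\tag{4.7}$$

In view of Propositions 4.1(ii) and 4.2, it suffices to prove that $\|h\|_{C^3}\le C\|\varphi\|_*/n$.

(a) Let $\ell\le n/2$. Substituting $s=\ell v$ in (4.6), we get

$$h(\ell)=\int_0^1\bigl(\varphi(\ell v)-\bar\varphi\bigr)v^{n-1}e^{\ell(1-v)}dv .$$

Here $v^{n-1}e^{\ell(1-v)}\le e^{-n(1-v)/4}$. Differentiation under the integral sign bounds $h,\dots,h'''$ by $C\|\varphi\|_{C^3}/n$.

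(b) The density $\rho$ is log-concave and has its maximum at $\ell_*=n-1$. In particular, $|\bar\varphi|\le\rho(\ell_*)\|\varphi\|_{L^1}$.

Suppose that $s\le\ell\le\ell_*$ or $s\ge\ell\ge\ell_*$. Then $\rho(s)\le\rho(\ell)$, and log-concavity gives

$$\frac{\rho(s)}{\rho(\ell)}\le\frac{\rho(s+\ell_*-\ell)}{\rho(\ell_*)}.$$

So the integral of $\rho$ over this range of $s$ is at most $\rho(\ell)/\rho(\ell_*)$. We use the first formula in (4.6) for $\ell\le\ell_*$ and the second for $\ell\ge\ell_*$. In either case,

$$|h(\ell)|\le2\|\varphi\|_{L^1}/\ell .$$

(c) Let $\ell\ge n/2$. By (b), $|h(\ell)|\le C\|\varphi\|_*/n$. Differentiating (4.7), we find for $j=0,1,2$ that

$$\ell h^{(j+1)}=(\varphi-\bar\varphi)^{(j)}+(\ell-n-j)h^{(j)}+jh^{(j-1)},$$

where the last term is absent for $j=0$. Since $|\ell-n-j|\le2\ell$, the required bounds for $h'$, $h''$ and $h'''$ follow in turn. $\square$

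## 5 Synthesis and final remarks

*Proof of Theorem 1.1.* (a) We begin with two reductions. If $\Omega$ is replaced by $\Omega\cap\{|x|<r\}$ and $r\to\infty$, then the eigenvalues, the measure and $\varepsilon(t)$ all converge to those of $\Omega$. So we may assume that $\Omega$ is bounded.

For $\gamma'>\gamma$ we have the identity [1]

$$R_{\gamma'}(\tau)=\frac1{B(\gamma+1,\gamma'-\gamma)}\int_0^\tau R_\gamma(\mu)(\tau-\mu)^{\gamma'-\gamma-1}d\mu ,$$

and the same identity holds for the Weyl expressions. Since $\varepsilon(d/\mu)\ge\varepsilon(d/\tau)$ for $\mu\le\tau$, inequality (1.3) passes from $\gamma$ to $\gamma'$ with the same $c_0$. So it suffices to prove (1.3) for one exponent not exceeding $\gamma_d$.

(b) *A fixed dimension.* By scaling, let $\tau=1$. For $0<\mu\le1$, Propositions 3.3 and 2.1(i) give

$$N(\mu)-N^{\mathsf W}(\mu)\le C\mu^{(d-1)/2}\varepsilon(d)N^{\mathsf W}(1)\le C\varepsilon(d)N^{\mathsf W}(1).$$

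Let $0<\gamma<1$. Then $(1-\mu)^{\gamma-1}-1$ is non-negative on $(0,1)$, with integral $\gamma^{-1}-1$. Using Proposition 2.2, we get

$$\begin{aligned}\gamma^{-1}\bigl(R^{\mathsf W}_\gamma(1)-R_\gamma(1)\bigr)&=R_1^{\mathsf W}(1)-R_1(1)+\int_0^1\bigl(N^{\mathsf W}-N\bigr)(\mu)\bigl((1-\mu)^{\gamma-1}-1\bigr)d\mu\\&\ge\bigl(c_d-C(\gamma^{-1}-1)\bigr)\varepsilon(d)N^{\mathsf W}(1).\end{aligned}$$

Also $R^{\mathsf W}_\gamma(1)\le N^{\mathsf W}(1)$. Hence for each $d$ there is $\gamma(d)\in[\frac12,1)$ for which (1.3) holds with $c_d/4$ in place of $c_0$.

(c) *High dimensions.* Let $n=d/2\ge4$ and $0<\gamma\le1$. Choose $t=n/\tau$ and use the notation of Section 4. Then

$$t^\gamma R_\gamma(\tau)=\sum_a(n-t\lambda_a)_+^\gamma .$$

Fix a smooth function $\vartheta$ with $0\le\vartheta\le1$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $0<\delta\le1$ write $u_+^\gamma=g_1(u)+g_2(u)$, where

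$$g_1(u)=\int_0^{u_+}\gamma v^{\gamma-1}\vartheta(v/\delta)\,dv .$$

Both $g_1$ and $g_2$ are non-decreasing. The function $g_2$ is constant on $[\delta,\infty)$, and $0\le g_2\le\delta^\gamma$. The function $g_1$ is smooth, $0\le g_1(u)\le u_+^\gamma$, and its first three derivatives are bounded by $C\delta^{-3}$.

Put $I_i=\int g_i(n-t\mu)\,dN^{\mathsf W}(\mu)$. Then

$$I_2\le\delta^\gamma N^{\mathsf W}(\tau),\qquad I_1+I_2=t^\gamma R^{\mathsf W}_\gamma(\tau)\ge N^{\mathsf W}\bigl((1-\tfrac1n)\tau\bigr)\ge\tfrac14N^{\mathsf W}(\tau).\tag{5.1}$$

For the smooth part we apply Proposition 4.3 with $\varphi(\ell)=e^\ell g_1(n-\ell)$. We have $\|\varphi\|_*\le Ce^n\delta^{-3}$. Since $N^{\mathsf W}(\mu)=Z(t\mu)^n/\Gamma(n+1)$, we also have $Z\bar\varphi=I_1$, and Stirling's formula gives

$$Ze^n\le Cn^{1/2}N^{\mathsf W}(\tau).$$

Together with Proposition 4.1(i), this yields

$$\sum_ag_1(n-t\lambda_a)\le\sum_ag_1(n-\ell_a)\le(1-\varepsilon)I_1+C\varepsilon\delta^{-3}n^{-1/2}N^{\mathsf W}(\tau).\tag{5.2}$$

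For the singular part we apply Proposition 3.3 at the levels $\mu=(n-v)/t$, $0<v<\delta$. For these levels $d/\mu\le4t$, and $\varepsilon(4t)\le4\varepsilon$ by Proposition 2.1(i). Therefore

$$\sum_ag_2(n-t\lambda_a)=\int_0^\delta g_2'(v)\,N\Bigl(\frac{n-v}t\Bigr)dv\le(1+C\varepsilon)I_2.\tag{5.3}$$

Add (5.2) and (5.3), and use (5.1):

$$R_\gamma(\tau)\le\Bigl(1-\varepsilon+C\varepsilon\bigl(\delta^\gamma+\delta^{-3}n^{-1/2}\bigr)\Bigr)R_\gamma^{\mathsf W}(\tau).$$

We choose $\delta=n^{-1/8}$. Since $\gamma\le1$ and $n\ge\sqrt d$, we have $\delta^\gamma+\delta^{-3}n^{-1/2}\le2d^{-\gamma/16}$. Thus

$$R_\gamma(\tau)\le\bigl(1-\varepsilon+C_1d^{-\gamma/16}\varepsilon\bigr)R^{\mathsf W}_\gamma(\tau)\tag{5.4}$$

with an absolute constant $C_1$.

(d) Fix $C_0\ge\log8$ such that $C_1e^{-C_0/16}\le\frac12$. If $\gamma=C_0/\log d\le1$, then $d\ge8$, so (5.4) applies. Moreover, $\varepsilon\ge\frac14\varepsilon(2t)=\frac14\varepsilon(d/\tau)$. Hence (1.3) holds for this $\gamma$ with $\frac18$ in place of $c_0$.

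Only finitely many dimensions satisfy $C_0/\log d>\frac12$. Let $\gamma_*$ be the largest of their exponents $\gamma(d)$ from (b). Let $c_0$ be the minimum of $\frac18$ and their constants $c_d/4$.

If $C_0/\log d\le\gamma_*$, the theorem follows from (5.4). Otherwise $C_0/\log d>\frac12$, and it follows from (b). $\square$

*Proof of Theorem 1.2.* Choose $d_0$ so that $\gamma_{d-1}\le\frac12$ for all $d\ge d_0$. Subscripts below indicate the underlying set.

(i) The interval $(0,L)$ has at most $L\mu_+^{1/2}/\pi$ Dirichlet eigenvalues below $\mu$. We separate variables as in [16] and apply Theorem 1.1 to $\omega$:

$$N_{\omega\times(0,L)}(\tau)\le\frac L\pi R_{1/2,\,\omega}(\tau)\le\frac L\pi R^{\mathsf W}_{1/2,\,\omega}(\tau)=N^{\mathsf W}_{\omega\times(0,L)}(\tau).$$

(ii) This is Pólya's tiling argument [22]. The cylinder $\omega\times(-M,JL+M)$ contains $J$ disjoint translates of $\Omega$. By domain monotonicity and (i),

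$$JN_\Omega(\tau)\le\Bigl(J+\frac{2M}L\Bigr)N^{\mathsf W}_\Omega(\tau).$$

Divide by $J$ and let $J\to\infty$. $\square$

**Remark 5.1.**

(i) The constants $\gamma_*$, $C_0$ and $d_0$ are effective, but we have not computed them. The proof gives $\gamma_*$ close to $1$ and a very large $d_0$. It does not decide whether $\gamma=\frac12$ is admissible in low dimensions.

(ii) The argument stops short of $\gamma=0$ at (5.3). The constant in (1.4) is independent of $d$ but is not small, so the singular part is harmless only when its weight $\delta^\gamma$ is small.

(iii) We have treated only the Dirichlet problem. The Neumann counterpart of Berezin's inequality is due to Kröger [15], and the history of both inequalities is surveyed in [5].

## References

1. M. Aizenman and E. H. Lieb, *On semi-classical bounds for eigenvalues of Schrödinger operators*, Phys. Lett. A 66 (1978), 427–429.
2. F. V. Atkinson, *Discrete and Continuous Boundary Problems*, Academic Press, 1964.
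3. M. Baur, *Exact Weyl formula for rectifiable Jordan domains*, arXiv:2612.01944.
4. F. A. Berezin, *Covariant and contravariant symbols of operators*, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972), 1134–1167.
5. R. L. Frank, A. Laptev and T. Weidl, *Schrödinger Operators: Eigenvalues and Lieb–Thirring Inequalities*, Cambridge University Press, 2023.
6. N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, *Pólya's conjecture for Euclidean balls*, Invent. Math. 234 (2023), 129–169.
7. N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, *Pólya's conjecture for Dirichlet eigenvalues of annuli*, J. London Math. Soc. 113 (2026).
8. R. L. Frank and S. Larson, *Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains*, Comm. Pure Appl. Math., doi:10.1002/cpa.70019.
9. L. Geisinger, A. Laptev and T. Weidl, *Geometrical versions of improved Berezin–Li–Yau inequalities*, J. Spectr. Theory 1 (2011), 87–109.
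10. I. C. Gohberg and M. G. Krein, *Theory and Applications of Volterra Operators in Hilbert Space*, Amer. Math. Soc., 1970.
11. E. M. Harrell and J. Stubbe, *On trace identities and universal eigenvalue estimates for some partial differential operators*, Trans. Amer. Math. Soc. 349 (1997), 1797–1809.
12. X. He and Z. Wang, *Pólya's conjecture for thin products*, Int. Math. Res. Not., to appear.
13. V. Ivrii, *Pointwise spectral asymptotics out of the diagonal near boundary*, arXiv preprint, July 2021.
14. R. Jiang and F. Lin, *Pólya's conjecture up to ε-loss and quantitative estimates for the remainder of Weyl's law*, arXiv:2507.04307.
15. P. Kröger, *Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space*, J. Funct. Anal. 106 (1992), 353–357.
16. A. Laptev, *Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces*, J. Funct. Anal. 151 (1997), 531–545.
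17. P. Li and S.-T. Yau, *On the Schrödinger equation and the eigenvalue problem*, Comm. Math. Phys. 88 (1983), 309–318.
18. H. M. Luk, *Stein's method for the Gamma distribution and related statistical applications*, Ph.D. thesis, University of Southern California, 1994.
19. A. D. Melas, *A lower bound for sums of eigenvalues of the Laplacian*, Proc. Amer. Math. Soc. 131 (2003), 631–636.
20. Yu. Netrusov and Yu. Safarov, *Weyl asymptotic formula for the Laplacian on domains with rough boundaries*, Comm. Math. Phys. 253 (2005), 481–509.
21. G. Pólya, *Mathematics and Plausible Reasoning*, Princeton University Press, 1954.
22. G. Pólya, *On the eigenvalues of vibrating membranes*, Proc. London Math. Soc. (3) 11 (1961), 419–433.
23. R. Speciel, *Planar Dirichlet eigenvalue bounds from a trace identity*, arXiv:2610.05636.
24. C. Stein, *Approximate Computation of Expectations*, Institute of Mathematical Statistics, 1986.
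25. Q. Tang and Z. Wang, *Strict Dirichlet Pólya inequality for simply connected planar domains*, arXiv:2610.13139.
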